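\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label={\normalfont(\roman*)}}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{eg}[subsubsection]{Example}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}

\title{Semi-infinite orbits and subring growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

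\begin{document}

\begin{abstract}
Let $A$ be an order of rank $n$ in a product of number fields, for instance $\Z^n$ or a ring of integers. The number of subrings of $A$ of index at most $X$ grows like a power of $X$ times a power of $\log X$, but the two exponents had been found only for $n\le 5$. We determine them for every $n$, with a power-saving error term. For $n\ge7$ the count is asymptotic to $cX^\alpha$, where $\alpha=\max_k\frac{k(n-1-k)+1}{n-1+k}$, and for $\Z^6$ it is asymptotic to $cX(\log X)^{15}$. We also find the abscissa of convergence of every local factor of the subring zeta function. The proof treats subrings as points of the affine Grassmannian and resembles the strategy by which Sakellaridis and Wang compute unramified $L$-factors: semi-infinite orbits bound the dimension of every family, and the families of critical dimension govern the Euler product.
\end{abstract}

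\maketitle
\tableofcontents

\section{Introduction}

\subsection{Orders and their zeta functions}

Let $A$ be a reduced commutative ring whose additive group is free of rank $n\ge 2$, and put $N=n-1$. The main examples are $\Z^n$ and the ring of integers of a number field of degree $n$. Subrings are always required to contain $1$. Let $a_A(m)$ be the number of subrings of index $m$, and set
\[
 s_A(X)=\sum_{m\le X}a_A(m),\qquad
 \zeta_A(s)=\sum_{m\ge1}a_A(m)m^{-s}=\prod_p\zeta_{A,p}(s).
\]
The local factors are $p$-adic integrals of the kind introduced in \cite{GSS}. The general theory of du Sautoy and Grunewald \cite{dSG} shows that $s_A(X)$ is asymptotic to a constant times a power of $X$ times a power of $\log X$. It expresses the exponents through a resolution of singularities, which does not make them explicit. The goal of this paper is to compute them.

The answer is known in low rank, by work of Datskovsky--Wright \cite{DW} for $n=3$, Nakagawa \cite{Na} and Liu \cite{Liu} for $n=4$, and Kaplan--Marcinek--Takloo-Bighash \cite{KMT} for $n=5$. In these cases the power of $X$ is $1$. For $n\ge6$, the best upper bound that we know of is $s_A(X)\ll X^{n/2-7/6+\epsilon}$, proved in \cite{KMT} for $\Z^n$ and for rings of integers. The coefficients $a_{\Z^n}(p^e)$ have been computed for small $e$ in \cite{Liu,AKKM}.

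Lower bounds come from a construction of Brakenhoff \cite{Br}: every subgroup $R$ with
\begin{equation}\label{e:sandwich}
 \Z+m^2A\subset R\subset \Z+mA
\end{equation}
is a subring. For $m=p$ prime, about $p^{k(N-k)}$ of these have index $p^{N+k}$. This leads to the two numbers
\begin{equation}\label{e:exponents}
 \beta=\max_{0\le k\le N}\frac{k(N-k)}{N+k},\qquad
 \alpha=\max\Bigl\{1,\ \max_{0\le k\le N}\frac{k(N-k)+1}{N+k}\Bigr\},
\end{equation}
and to the bound $s_A(X)\gg X^\alpha$; see Isham \cite{Is}. We have $\beta<\alpha$, and both are asymptotic to $(3-2\sqrt2)n\approx0.17n$. Our main theorem says that $\alpha$ is the true exponent. Let $r_A$ be the number of Galois orbits of two-element subsets of $\Hom(A,\overline\Q)$.

\begin{thm}[See \S\ref{s:asymptotics}]\label{t:main}
There are a constant $\eta>0$, depending only on $n$, and a polynomial $P_A$ with positive leading coefficient, such that
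\[
 s_A(X)=X^\alpha P_A(\log X)+O_A(X^{\alpha-\eta}),\qquad
 \deg P_A=\begin{cases} r_A-1& n\le5,\\ r_A& n=6,\\ 0& n\ge7.\end{cases}
\]
For $n\ge7$ the maximum defining $\alpha$ is attained at a unique $k$, and
\[
 P_A=\frac1{k(N-k)+1}\prod_p\Bigl(1-\frac1p\Bigr)\zeta_{A,p}(\alpha).
\]
\end{thm}

The new cases are those with $n\ge6$, although the proof is the same in all ranks. An order of index $m$ in a number field $K$ has discriminant $m^2\disc K$. Hence, in every field of degree $n\ge7$, the number of orders of absolute discriminant at most $X$ is asymptotic to $c_KX^{\alpha/2}$. In contrast with lower degrees, the Galois group has no effect on the order of growth.

\begin{eg}
For $A=\Z^6$ we have $r_A=15$, so $s_A(X)\sim cX(\log X)^{15}$. The first exponents compare with the upper bound of \cite{KMT} as follows.
\[
\begin{array}{c|ccccc}
 n&6&7&8&9&10\\ \hline
 \alpha&1&9/8&13/10&16/11&21/13\\
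 n/2-7/6&11/6&7/3&17/6&10/3&23/6
\end{array}
\]
\end{eg}

\subsection{Local factors and typical subrings}

The subrings \eqref{e:sandwich} also show that $\zeta_{A,p}(s)$ diverges at $s=\beta$; see \cite{Br,Is}. We prove the matching upper bound, including at the ramified primes.

\begin{thm}[See \S\ref{s:local}]\label{t:local}
Let $p$ be a prime and $\delta=\frac12v_p(\disc A)$. For all $e\ge0$,
\[
 a_A(p^e)\le C_n(1+e+\delta)^{2^n}p^{\beta(e+\delta)},
\]
where $C_n$ depends only on $n$. The abscissa of convergence of $\zeta_{A,p}$ is $\beta$, and $\limsup_{m\to\infty}\log a_A(m)/\log m=\beta$.
\end{thm}

The group $A/R$ can always be generated by $n-1$ elements. Isham and Kaplan \cite{IK} proved that, for large $n$, it needs many generators for most subrings of $\Z^n$. In fact it almost always needs the largest possible number.

\begin{cor}[See \S\ref{s:asymptotics}]\label{c:corank}
Let $n\ge7$. For some $\eta>0$, the number of subrings $R$ of index at most $X$ for which $A/R$ is generated by $n-2$ elements is $O_A(X^{\alpha-\eta})$.
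\end{cor}

\subsection{The affine Grassmannian and the main estimate}

Our use of semi-infinite orbits draws on the work of Sakellaridis and Wang \cite{SW} on arc spaces of spherical varieties. Given a point $x_0$ of an affine spherical variety, they study the locus of points $g$ of the affine Grassmannian for which $x_0g$ is integral, through its intersections with semi-infinite orbits \cite[\S4.3]{SW}. Extending an argument of Mirkovi\'c and Vilonen \cite[\S3]{MV}, they bound the dimension of a component by $\langle\rho,\lambda-\lambda'\rangle$, where $\lambda,\lambda'$ index semi-infinite orbits met by its closure \cite[\S4.4]{SW}. They then isolate the components of critical dimension, and show that these determine an Euler product \cite[\S6.4]{SW}.

We take the group $\mathrm{GL}_n$, and let $x_0$ be the multiplication table of the split algebra $L^n$ over a local field $L$. The locus in question then consists of the lattices that are closed under multiplication. The orbit of $x_0$ is not spherical and $L$ has mixed characteristic, so the theorems of \cite{SW} do not apply, and our proofs do not quote them. Our argument differs from theirs in three ways.

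First, our estimate is infinitesimal. Instead of intersecting with the boundaries of semi-infinite orbits, we differentiate the conditions that define their closures. This attaches to each order $R\subset L^n$ a number $d(R)$, which plays the role of the dimension of the family through $R$ and controls point counts at every prime.

Second, we use all $n!$ Borel subgroups containing the diagonal torus, as in Kamnitzer's work \cite{Ka}, and we average over them. For a local ring $R$ of colength $e$, this produces a single coweight $\mu_1\le\dots\le\mu_N$ of sum $e$.

Third, we bring in the multiplication. If two functions vanish on two sets, their product vanishes on the union; this is the observation behind Castelnuovo's classical bound for Hilbert functions. It improves the estimate to
\begin{equation}\label{e:intro}
 d(R)\le\sum_{1\le r<m\le N}\Bigl(\min\bigl(\mu_m,\ \mu_{\lceil r/2\rceil}+\mu_{\lfloor r/2\rfloor+1}\bigr)-\mu_r\Bigr).
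\end{equation}
The first entry of the minimum is the averaged form of the bound of \cite{MV,SW}; see Remark \ref{r:width}. Optimizing \eqref{e:intro} gives the following statement, which is analogous to the semi-smallness inequality of \cite{SW}.

\begin{thm}[See Theorem \ref{t:critical}]
Let $\fo$ be the ring of integers of $L$, with uniformizer $\varpi$, and let $R\subset\fo^n$ be an order of colength $e\ge1$. Then $d(R)\le\beta e$ and $d(R)\le\alpha e-1$. The second inequality is strict unless $e=1$, or $\fo+\varpi^2\fo^n\subset R\subset\fo+\varpi\fo^n$.
\end{thm}

We call $\alpha e-1$ the \emph{critical dimension}. A family of that dimension contributes about $1/p$ to $\zeta_{A,p}(\alpha)$, and therefore contributes to the pole of $\zeta_A$.

\subsection{Organization of the paper}

In \S\ref{s:orders} we describe the position of an order with respect to the semi-infinite orbits. Section \ref{s:dimension} contains the dimension estimates, which are the core of the argument. In \S\ref{s:counts} we convert them into bounds for the number of subrings, and in \S\ref{s:arith} we deduce the theorems above. Appendix \ref{s:appendix} proves the elementary inequalities used in \S\ref{s:critical}.

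\subsection{Index of notation}\

\medskip
\noindent
\begin{tabular}{p{.2\textwidth}p{.72\textwidth}}
$A_p$ & the ring $A\otimes\Z_p$.\\
$L,\ \fo,\ v,\ \fp^c$ & a complete discretely valued field, its valuation ring, its valuation, and the ideal $\{v\ge c\}$.\\
$\len$ & length of $\fo$-modules, scaled so that $\len(\fo/\fp^c)=c$.\\
$\Omega$ & a set of $n$ elements; $L^\Omega$ is the algebra of functions on it.\\
$J_S$ & the ideal of an order $R$ formed by the functions vanishing on $S$.\\
$\varphi(S),\ c(x\mid S)$ & the position of $R$ with respect to semi-infinite orbits (\S\ref{s:semiinf}).\\
$\mu_r(B)$ & the averaged coweight of a block $B$ (\S\ref{s:blocks}).\\
$T(R),\ d(R)$ & the tangent module and its relative length (\S\ref{s:tangent}).\\
$\Psi$ & the right-hand side of \eqref{e:intro} (\S\ref{s:average}).\\
$y_+$ & $\max(y,0)$.
\end{tabular}

\section{Orders in a split algebra}\label{s:orders}

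In this section and the next, $L$ is a complete discretely valued field with valuation ring $\fo$ and maximal ideal $\fm$. We do not insist that the value group $v(L^\times)\subset\mathbb R$ be $\Z$. An \emph{order} is an $\fo$-subalgebra $R\subset\fo^\Omega$ of finite colength.

\subsection{Semi-infinite orbits}\label{s:semiinf}

Fix an order $R$. For $S\subset\Omega$, let $R_S\subset\fo^S$ and $J_S\subset R$ be the image and the kernel of restriction to $S$. For $x\notin S$, put
\[
 \varphi(S)=\len(\fo^S/R_S),\qquad c(x\mid S)=\min\{v(b(x)): b\in J_S\}.
\]
We write $S\cup x$ for $S\cup\{x\}$, and sometimes list the elements of $S$ after the bar. Evaluation at $x$ is an element $\ev_x$ of $R^\vee=\Hom_\fo(R,\fo)$. The Pl\"ucker vector $\ev_S=\bigwedge_{x\in S}\ev_x$ lies in $\bigwedge^{|S|}R^\vee$ and is defined up to sign.

A total order on $\Omega$ determines a flag in $L^\Omega$, and hence a Borel subgroup. The orbits of its unipotent radical on lattices are the \emph{semi-infinite orbits}. The one containing $R$ is indexed by the coweight
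\begin{equation}\label{e:coweight}
 \lambda_<(R)=\bigl(c(x\mid\{y:y<x\})\bigr)_{x\in\Omega}.
\end{equation}
By part (i) of the next lemma, knowing $\varphi$ amounts to knowing this orbit for all $n!$ total orders.

\begin{lem}\label{l:basic}
Let $S,S'\subset\Omega$, and let $x\in\Omega$ lie in neither.
\begin{enumerate}
\item We have $\varphi(S\cup x)=\varphi(S)+c(x\mid S)$. Consequently, for $y\notin S\cup x$,
\begin{equation}\label{e:exchange}
 c(x\mid S\cup y)-c(x\mid S)=c(y\mid S\cup x)-c(y\mid S).
\end{equation}
\item We have $c(x\mid\emptyset)=0$ and $c(x\mid S)\le c(x\mid S\cup S')\le c(x\mid S)+c(x\mid S')$.
\item The vector $\ev_S$ lies in $\fp^{\varphi(S)}\bigwedge^{|S|}R^\vee$. If $\ell$ is a linear form on $L^\Omega$ with $\ev_S\wedge\,\ell\in\fp^{\varphi(S)+c}\bigwedge^{|S|+1}R^\vee$, then $\ell(J_S)\subset\fp^c$.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel of $R_{S\cup x}\to R_S$ is $\fp^{c(x\mid S)}$, placed at $x$. This gives the first formula in (i), and \eqref{e:exchange} follows by computing $\varphi(S\cup x\cup y)$ in two ways. Part (ii) holds because $1\in R$ and $J_SJ_{S'}\subset J_{S\cup S'}\subset J_S$.

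For (iii), note that $R_S^\vee$ is a direct summand of $R^\vee$ with quotient $J_S^\vee$. The forms $\ev_y$, $y\in S$, span a sublattice of $R_S^\vee$ of colength $\varphi(S)$. So $\ev_S$ is a scalar of valuation $\varphi(S)$ times a generator $\omega$ of $\bigwedge^{|S|}R_S^\vee$. Wedging with $\omega$ identifies $J_S^\vee$ with a direct summand of $\bigwedge^{|S|+1}R^\vee$, and the claim follows.
\end{proof}

\subsection{Blocks and the averaged coweight}\label{s:blocks}

Since $\fo$ is complete, $R$ is a product of local rings. Thus $R=\prod_BR_B$ for a partition of $\Omega$ into subsets $B$, which we call \emph{blocks}. Every function in $R$ is constant modulo $\fm$ on each block. It follows that
\[
 \varphi(\Omega)=\sum_B\varphi(B),\qquad c(x\mid S)=c(x\mid S\cap B)\quad\text{for }x\in B,
\]
and that the last number is positive when $S$ meets $B$.

\begin{defn}
Let $B$ be a block with $M+1$ elements. For $1\le r\le M$, let $\mu_r(B)$ be the average of $c(x\mid S)$ over all $x\in B$ and all $S\subset B\setminus\{x\}$ with $|S|=r$.
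\end{defn}

\begin{lem}\label{l:mu}
We have $0<\mu_1(B)\le\dots\le\mu_M(B)$ and $\sum_r\mu_r(B)=\varphi(B)$.
\end{lem}

\begin{proof}
The inequalities follow from Lemma \ref{l:basic}(ii) and the positivity just noted. By Lemma \ref{l:basic}(i), every enumeration $x_0,\dots,x_M$ of $B$ satisfies $\varphi(B)=\sum_{r=1}^Mc(x_r\mid x_0,\dots,x_{r-1})$. Average over the enumerations.
\end{proof}

\section{Dimension estimates}\label{s:dimension}

We keep the order $R$ fixed. The main result of this section is Theorem \ref{t:critical}.

\subsection{The tangent module}\label{s:tangent}

Consider the $L$-linear maps $\xi:L^\Omega\to L^\Omega$ with $\xi(1)=0$, and write $\xi_x=\ev_x\circ\,\xi$. We think of $\xi$ as a first-order motion of the lattice $R$.

\begin{defn}\label{d:tangent}
Let $T(R)$ be the $\fo$-module of those $\xi$ which satisfy the following two conditions.
\begin{enumerate}[label=(T\arabic*)]
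\item For every nonempty $S=\{x_1,\dots,x_s\}\subset\Omega$,
\[
 \sum_{i=1}^s\ev_{x_1}\wedge\dots\wedge\xi_{x_i}\wedge\dots\wedge\ev_{x_s}\in\fp^{\varphi(S)}\textstyle\bigwedge^sR^\vee.
\]
\item For all $b,b'\in R$, we have $\xi(b)b'+b\,\xi(b')-\xi(bb')\in R$.
\end{enumerate}
Let $T_0(R)$ be the module of those $\xi$ with $\xi(R)\subset R$, and put $d(R)=\len(T(R)/T_0(R))$.
\end{defn}

An element of $T_0(R)$ plainly satisfies (T2). It also satisfies (T1), because the sum in (T1) is the image of $\ev_S$ under the induced endomorphism of $\bigwedge^sR^\vee$. So $T_0(R)\subset T(R)$. Condition (T1) is the linearization of the condition that the lattice stay in the closure of each of its semi-infinite orbits, and (T2) is the linearization of closure under multiplication. The finiteness of $d(R)$ is part of Proposition \ref{p:order} below.

\subsection{Moving one point}

Fix a total order on $\Omega$. For $P\subset\Omega$, let $T^P$ be the submodule of $T(R)$ defined by $\xi_y=0$ for all $y\in P$. Given $x\in\Omega$, take for $P$ the set of predecessors of $x$, and put $c=c(x\mid P)$. Let $\mathcal D_x$ be the image of
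\begin{equation}\label{e:Dx}
 T^P\longrightarrow\Hom_\fo(R,L/\fp^c),\qquad \xi\mapsto\xi_x\bmod\fp^c.
\end{equation}

\begin{lem}\label{l:filtration}
We have $d(R)\le\sum_{x\in\Omega}\len\mathcal D_x$.
\end{lem}

\begin{proof}
As $P$ runs through the initial segments of $\Omega$, the modules $T^P+T_0(R)$ filter $T(R)/T_0(R)$. So it is enough to show that the kernel of \eqref{e:Dx} lies in $T^{P\cup x}+T_0(R)$. Choose $j\in J_P$ with $v(j(x))=c$. If $\xi$ is in the kernel, the map $\xi':b\mapsto(\xi_x(b)/j(x))\,j$ belongs to $T_0(R)$, and $\xi-\xi'\in T^{P\cup x}$.
\end{proof}

\begin{lem}\label{l:derivation}
Every $\partial\in\mathcal D_x$ has the following properties.
\begin{enumerate}
\item It vanishes on $1$ and on $J_{\{x\}}^2$.
\item For $S\subset P$, it maps $J_S$ into $\fp^{c(x\mid S)}/\fp^c$.
\item For $S\subset P$ and $y\in P\setminus S$, it maps $J_{S\cup x}$ into $\fp^{c(x\mid S\cup y)}/\fp^c$.
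\end{enumerate}
\end{lem}

\begin{proof}
Let $\partial$ come from $\xi\in T^P$. For $b,b'\in J_{\{x\}}$, the element of $R$ in (T2) vanishes on $P$, and its value at $x$ is $-\xi_x(bb')$. That value therefore lies in $\fp^c$, which proves (i).

Condition (T1) for $S\cup x$ has only one nonzero term, namely $\pm\ev_S\wedge\,\xi_x$. So (ii) follows from parts (i) and (iii) of Lemma \ref{l:basic}.

For (iii), write $J_S=\fo w\oplus J_{S\cup y}$ with $v(w(y))=c(y\mid S)$. Decompose $b\in J_{S\cup x}$ accordingly as $b=zw+w'$. Since $v(b(y))\ge c(y\mid S\cup x)$, equation \eqref{e:exchange} gives
\[
 v(z)\ge c(x\mid S\cup y)-c(x\mid S).
\]
Now apply (ii) to $w\in J_S$ and to $w'\in J_{S\cup y}$.
\end{proof}

Part (iii) compares two total orders that differ by the transposition of $x$ and $y$. It is the only place where we need a relation of semisimple rank one between different semi-infinite orbits.

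\begin{prop}\label{p:order}
For $x\in\Omega$, let $x_1<\dots<x_m$ be the predecessors of $x$ that lie in its block. For $1\le r<m$, put $i=\lceil r/2\rceil$ and
\begin{align*}
 U_r(x)&=c(x\mid x_1,\dots,x_m)-c(x\mid x_1,\dots,x_r),\\
 V_r(x)&=c(x_r\mid x,x_1,\dots,x_{i-1})+c(x_r\mid x,x_i,\dots,x_{r-1})-c(x_r\mid x,x_1,\dots,x_{r-1}).
\end{align*}
Then $d(R)\le\sum_{x}\sum_{1\le r<m}\min(U_r(x),V_r(x))$.
\end{prop}

\begin{proof}
We bound $\len\mathcal D_x$ and apply Lemma \ref{l:filtration}. By \S\ref{s:blocks} we have $c=c(x\mid x_1,\dots,x_m)$. If $m=0$, then $c=0$, and $\mathcal D_x=0$ by Lemma \ref{l:derivation}(ii) with $S=\emptyset$. Assume $m\ge1$, and put
\[
 I_r=J_{\{x,x_1,\dots,x_r\}},\qquad \mathcal D^r=\{\partial\in\mathcal D_x:\partial(I_r)=0\}\qquad(0\le r<m).
\]
Since $R=\fo\oplus I_0$, we have $\mathcal D^0=0$. Lemma \ref{l:derivation}(iii), with $S=\{x_1,\dots,x_{m-1}\}$ and $y=x_m$, shows that $\mathcal D^{m-1}=\mathcal D_x$.

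Let $1\le r<m$. Write $I_{r-1}=\fo u\oplus I_r$, where $v(u(x_r))=c(x_r\mid x,x_1,\dots,x_{r-1})$. By Lemma \ref{l:derivation}(iii), the map $\partial\mapsto\partial(u)$ embeds $\mathcal D^r/\mathcal D^{r-1}$ into $\fp^{c(x\mid x_1,\dots,x_r)}/\fp^c$. This is a cyclic module of length $U_r(x)$.

Next, choose $b\in R$ vanishing at $x,x_1,\dots,x_{i-1}$ and $b'\in R$ vanishing at $x,x_i,\dots,x_{r-1}$, each with the least possible valuation at $x_r$. Then $bb'\in I_{r-1}$, so $bb'\in zu+I_r$ with $v(z)=V_r(x)$. For $\partial\in\mathcal D^r$, Lemma \ref{l:derivation}(i) gives $z\,\partial(u)=\partial(bb')=0$. Hence $\mathcal D^r/\mathcal D^{r-1}$ is cyclic and killed by $z$, so its length is at most $V_r(x)$ as well.
\end{proof}

\subsection{Averaging over the Weyl group}\label{s:average}

For $\mu=(\mu_1,\dots,\mu_M)$ and $1\le r<M$, put
\begin{equation}\label{e:Psi}
 \nu_r=\mu_{\lceil r/2\rceil}+\mu_{\lfloor r/2\rfloor+1},\qquad
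 \Psi(\mu)=\sum_{1\le r<m\le M}\bigl(\min(\mu_m,\nu_r)-\mu_r\bigr).
\end{equation}

\begin{thm}\label{t:average}
We have $d(R)\le\sum_B\Psi(\mu(B))$, the sum being over the blocks of $R$.
\end{thm}

\begin{proof}
Proposition \ref{p:order} holds for every total order, so we may choose one uniformly at random. Fix a block $B$ and an integer $m<|B|$, and let $x$ be the $(m+1)$st element of $B$. The tuple $(x_1,\dots,x_m,x)$ is uniformly distributed among the tuples of distinct elements of $B$. Each term $c(y\mid S)$ occurring in $U_r(x)$ or $V_r(x)$ therefore has mean $\mu_{|S|}(B)$. The three sets in $V_r(x)$ have $\lceil r/2\rceil$, $\lfloor r/2\rfloor+1$ and $r$ elements. So $U_r(x)$ has mean $\mu_m-\mu_r$, and $V_r(x)$ has mean $\nu_r-\mu_r$. The mean of a minimum is at most the minimum of the means.
\end{proof}

\begin{rem}\label{r:width}
Suppose that $R$ is local, and put $\mu_0=0$. For a total order $<$ with opposite $>$, the quantity $|\langle\rho,\lambda_<(R)-\lambda_>(R)\rangle|$, with $\rho$ taken for $<$, is the bound given by the argument of \cite[\S4.4]{SW} for a family with generic member $R$. Its mean over all orders is $\sum_{0\le r<m\le N}(\mu_m-\mu_r)$. The terms $U_r$ alone give this sum with the terms $r=0$ removed, a saving due to the condition $1\in R$.
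\end{rem}

\subsection{Critical dimension}\label{s:critical}

For $M\ge1$ and $\sigma\ge0$, put
\begin{gather*}
 \beta_M=\max_{0\le k\le M}\frac{k(M-k)}{M+k},\qquad
 \gamma_M=\max_{0\le k\le M}\frac{k(M-k)+1}{M+k},\\
 \kappa_M(\sigma)=\min_{0\le k\le M}\bigl(\sigma(M+k)-k(M-k)\bigr).
\end{gather*}
Thus $\beta=\beta_N$ and $\alpha=\max(1,\gamma_N)$. The function $\kappa_M$ is strictly increasing, with $\kappa_M(\beta_M)=0$ and $\kappa_M(\gamma_M)=1$. The next two lemmas are proved in Appendix \ref{s:appendix}.

\begin{lem}\label{l:exponents}
The sequence $\beta_M$ is nondecreasing. We have $\gamma_1=\gamma_5=1$ and $\gamma_2<\gamma_3<\gamma_4<\cdots$. The maximum defining $\gamma_M$ is attained at a unique $k$.
\end{lem}

\begin{lem}\label{l:LP}
Let $\sigma\ge\beta_M$ and $0\le\mu_1\le\dots\le\mu_M$. Then
\[
 \Psi(\mu)\le\sigma\sum_{r=1}^M\mu_r-\kappa_M(\sigma)\,\mu_1.
\]
If $\sigma>\beta_M$ and equality holds, then $\mu_1=\dots=\mu_{\lceil M/2\rceil}$.
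\end{lem}

\begin{thm}\label{t:critical}
Let $R$ be an order and $e=\len(\fo^\Omega/R)$.
\begin{enumerate}
\item We have $d(R)\le\beta e$.
\item Suppose that $v(L^\times)=\Z$ and $e\ge1$. Then $d(R)\le\alpha e-1$. The inequality is strict unless $n\le6$ and $e=1$, or $n\ge6$ and $\fo+\fm^2\fo^\Omega\subset R\subset\fo+\fm\fo^\Omega$.
\end{enumerate}
\end{thm}

\begin{proof}
Blocks with one element contribute neither to $e$ nor to the bound of Theorem \ref{t:average}. Combining that theorem with Lemmas \ref{l:mu}, \ref{l:exponents} and \ref{l:LP}, we obtain for every $\sigma\ge\beta$
\[
 d(R)\le\sigma e-\sum_{|B|\ge2}\kappa_{|B|-1}(\sigma)\,\mu_1(B).
\]
Taking $\sigma=\beta$ proves (i).

For (ii), take $\sigma=\alpha$. There is at least one block with $|B|\ge2$, and each such block has $\mu_1(B)\ge1$. By Lemma \ref{l:exponents}, we have $\alpha\ge\gamma_M$, and hence $\kappa_M(\alpha)\ge1$, for $1\le M\le N$. This proves the inequality.

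Suppose that it is an equality. Then exactly one block $B$ has more than one element. Writing $|B|=M+1$, we must have $\gamma_M=\alpha$ and $\mu_1(B)=1$. Since $\alpha>\beta_M$, Lemma \ref{l:LP} also gives $\mu_h(B)=1$ for $h=\lceil M/2\rceil$. By Lemma \ref{l:exponents}, the equation $\gamma_M=\alpha$ leaves two cases.

In the first case $M=1$ and $\alpha=1$. Then $n\le6$ and $e=\mu_1(B)=1$.

In the second case $M=N\ge5$, so $B=\Omega$ and $R\subset\fo+\fm\fo^\Omega$. The numbers $c(x\mid S)$ with $|S|=h$ are positive integers of mean $1$, so they all equal $1$. The set $\Omega\setminus\{x\}$ is a union of two sets of size $h$. Hence $c(x\mid\Omega\setminus\{x\})\le2$ by Lemma \ref{l:basic}(ii). As this holds for all $x$, we get $\fm^2\fo^\Omega\subset R$.
\end{proof}

\section{From dimensions to point counts}\label{s:counts}

We return to the ring $A$ and fix a prime $p$. Let $L$ be the smallest extension of $\Q_p$ that splits $A\otimes\Q_p$, so that $[L:\Q_p]\le n!$. Normalize $v(p)=1$ and $|y|=p^{-v(y)}$, and let $\Omega=\Hom(A,\fo)$. A subring $R\subset A_p$ of index $p^e$ gives an order $R_\fo=R\otimes\fo\subset\fo^\Omega$, with
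\begin{equation}\label{e:colength}
 \len(\fo^\Omega/R_\fo)=e+\delta,\qquad\delta=\tfrac12v_p(\disc A).
\end{equation}
If $p\nmid\disc A$, then $L$ is unramified and $A\otimes\fo=\fo^\Omega$.

\subsection{A volume estimate}

The following lemma is a familiar combination of B\'ezout's theorem with the change of variables formula. We normalize the measure on $\Q_p^D$ by $\vol(\Z_p^D)=1$.

\begin{lem}\label{l:volume}
Let $F_j=g_j/h$ for $1\le j\le M$, where $h\in\Q_p[y_1,\dots,y_D]$ and $g_j\in L[y_1,\dots,y_D]$ have degree at most $\Delta$. Let $\Lambda>0$, and let $\Sigma\subset\Q_p^D$ be a measurable set on which $h\ne0$ and $|F_j|\le1$ for all $j$. Suppose that, at each point of $\Sigma$, some $D\times D$ minor of the matrix $(\partial F_j/\partial y_i)$ has absolute value at least $\Lambda$. Then
\[
 \vol(\Sigma)\le\binom{M[L:\Q_p]}{D}\Delta^D\Lambda^{-1}.
\]
\end{lem}

\begin{proof}
Expand the $F_j$ in a $\Z_p$-basis of $\fo$. The components are rational functions over $\Q_p$ of the same shape, and they are bounded by $1$ on $\Sigma$. Each minor of the original Jacobian matrix is an $\fo$-linear combination of minors of the Jacobian matrix of the components. So we may assume that $L=\Q_p$.

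For a choice $F$ of $D$ of the functions, let $\Sigma_F\subset\Sigma$ be the set where the Jacobian of $F$ has absolute value at least $\Lambda$. These sets cover $\Sigma$, and
\[
 \Lambda\vol(\Sigma_F)\le\int_{\Sigma_F}|\operatorname{Jac}F|=\int_{\Z_p^D}\#\bigl(F^{-1}(z)\cap\Sigma_F\bigr)\,dz.
\]
The points of $F^{-1}(z)\cap\Sigma_F$ are nonsingular solutions of $D$ equations $g_j=z_jh$ of degree at most $\Delta$. By B\'ezout's theorem there are at most $\Delta^D$ of them.
\end{proof}

\subsection{Counting subrings}

\begin{prop}\label{p:count}
Let $\mathcal R$ be a set of subrings of $A_p$ of index $p^e$, and suppose that $d(R_\fo)\le d$ for all $R\in\mathcal R$. Then
\[
 \#\mathcal R\le C_n(1+e+\delta)^{2^n}p^d,
\]
where $C_n$ depends only on $n$.
\end{prop}

\begin{proof}
The function $\varphi$ of $R_\fo$ takes its values in $\frac1{n!}\Z\cap[0,e+\delta]$. So there are $O_n((1+e+\delta)^{2^n})$ possibilities for it, and it suffices to prove that $\#\mathcal R\ll_np^d$ when all members of $\mathcal R$ have the same $\varphi$.

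Choose a basis of $A_p$, and use it to identify $(A\otimes\Q_p)^N$ with $\Q_p^D$, where $D=nN$. Put $b_0=1$. Let $\Sigma$ be the set of $(b_1,\dots,b_N)\in A_p^N$ such that $b_0,\dots,b_N$ is a basis of a member of $\mathcal R$. Each member accounts for an open set of volume $p^{-Ne}\prod_{i=1}^N(1-p^{-i})$, so
\begin{equation}\label{e:volbases}
 \vol(\Sigma)\ge\tfrac14p^{-Ne}\,\#\mathcal R.
\end{equation}

We apply Lemma \ref{l:volume} with $h=\det(b_0,\dots,b_N)$, and with the following functions as the $F_j$:
\begin{itemize}
\item for each nonempty $S\subset\Omega$, the $|S|\times|S|$ minors of the matrix $(b_i(x))_{x\in S,\,0\le i\le N}$, divided by a fixed element of $L$ of valuation $\varphi(S)$;
\item the structure constants $m_{ij}^l$, defined by $b_ib_j=\sum_lm_{ij}^lb_l$.
\end{itemize}
By Cramer's rule they have the required shape, and their number and degrees are bounded in terms of $n$. They are integral on $\Sigma$: the first kind by Lemma \ref{l:basic}(iii), and the second because the members of $\mathcal R$ are rings.

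Fix a point of $\Sigma$, corresponding to $R\in\mathcal R$. Identify a tangent vector in $L^D=(L^\Omega)^N$ with the linear map $\xi$ for which $\xi(1)=0$ and the $\xi(b_i)$ are its components. The derivatives along $\xi$ of the functions of the first kind are all integral exactly when (T1) holds for $R_\fo$. Differentiating the definition of the structure constants gives
\[
 \sum_ldm_{ij}^l(\xi)\,b_l=\xi(b_i)b_j+b_i\,\xi(b_j)-\xi(b_ib_j),
\]
so the derivatives of the functions of the second kind are all integral exactly when (T2) holds. Thus
\[
 T(R_\fo)=\{\xi: dF_j(\xi)\in\fo\text{ for all }j\}.
\]

This module is a lattice, so the forms $dF_j$ generate its dual. It contains $T_0(R_\fo)=R_\fo^N$ with colength $d(R_\fo)$, while $\fo^D=(A\otimes\fo)^N$ contains $R_\fo^N$ with colength $Ne$. The least valuation of a $D\times D$ minor of the Jacobian matrix is therefore $d(R_\fo)-Ne$. Lemma \ref{l:volume}, with $\Lambda=p^{Ne-d}$, gives $\vol(\Sigma)\ll_np^{d-Ne}$. Comparing with \eqref{e:volbases} finishes the proof.
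\end{proof}

\section{Arithmetic corollaries}\label{s:arith}

\subsection{Local factors}\label{s:local}

\begin{proof}[Proof of Theorem \ref{t:local}]
Subrings of $A$ of index $p^e$ correspond to subrings of $A_p$ of the same index. The upper bound follows from \eqref{e:colength}, Theorem \ref{t:critical}(i) and Proposition \ref{p:count}. It shows that $\zeta_{A,p}(s)$ converges for $\Re s>\beta$. Since $a_A$ is multiplicative, it also gives $a_A(m)\ll_{A,\epsilon}m^{\beta+\epsilon}$.

For the lower bounds we use Brakenhoff's subrings \eqref{e:sandwich} with $m=p^j$. The quotient $(\Z+p^jA)/(\Z+p^{2j}A)$ is isomorphic to $(\Z/p^j)^N$. The graphs of homomorphisms $(\Z/p^j)^{N-k}\to(\Z/p^j)^k$ are $p^{jk(N-k)}$ subgroups of index $p^{jk}$ in it. Hence $a_A(p^{j(N+k)})\ge p^{jk(N-k)}$. For $k$ attaining $\beta$, this says that $a_A(m)\ge m^\beta$ for infinitely many powers $m$ of $p$.
\end{proof}

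\subsection{Euler product}

Let $K_2$ be the \'etale $\Q$-algebra attached to the Galois set of two-element subsets of $\Hom(A,\overline\Q)$. Its zeta function $\zeta_{K_2}$ is a product of $r_A$ Dedekind zeta functions. For $n\ge6$ we have $\alpha=\gamma_N$, and we let $k$ be the unique integer attaining it. The families of critical dimension give rise to the Euler product
\[
 Z(s)=\begin{cases}
 \zeta_{K_2}(s)& n\le5,\\
 \zeta_{K_2}(s)\,\zeta(7s-6)& n=6,\\
 \zeta\bigl((N+k)s-k(N-k)\bigr)& n\ge7.
 \end{cases}
\]

\begin{prop}\label{p:euler}
There is an $\eta>0$, depending only on $n$, such that $H(s)=\zeta_A(s)/Z(s)$ is a Dirichlet series that converges absolutely for $\Re s\ge\alpha-\eta$. Moreover $H(\alpha)>0$.
\end{prop}

\begin{proof}
We take $\eta$ small in terms of $n$, and in particular less than $\alpha-\beta$. For a Dirichlet series $F$, let $\|F\|$ be the sum of the absolute values of its terms at $s=\alpha-\eta$. This norm is submultiplicative, and the symbols $O(\cdot)$ applied to series below refer to it. By Theorem \ref{t:local}, each local factor of $H$ has finite norm and is positive at $s=\alpha$. It remains to prove that the local factor of $H$ is $1+O(p^{-1-\eta})$ for $p\nmid\disc A$.

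Call a subring $R\subset A_p$ \emph{shallow} if $\Z_p+p^2A_p\subset R\subset\Z_p+pA_p$. By faithful flatness, this condition may be checked after tensoring with $\fo$. Call $R$ \emph{exceptional} if $n\le6$ and its index is $p$, or if $n\ge6$ and it is shallow.

Let $R$ be a subring of index $p^e>1$ that is not exceptional. Theorem \ref{t:critical} gives $d(R_\fo)\le\beta e$ and $d(R_\fo)<\alpha e-1$. Since $d(R_\fo)$ is an integer, the second bound improves to $d(R_\fo)\le\alpha e-1-1/u$, where $u$ is the denominator of $\alpha$. A convex combination of the two bounds, with small weight on the first, gives
\[
 d(R_\fo)\le(\alpha-2\eta)e-1-\eta
\]
for all small $\eta$. By Proposition \ref{p:count}, the total contribution of these subrings to $\zeta_{A,p}$ has norm
\begin{equation}\label{e:tail}
 \ll p^{-1-\eta}\sum_{e\ge1}(1+e)^{2^n}2^{-\eta e}\ll p^{-1-\eta}.
\end{equation}

We count the exceptional subrings directly. Subrings of index $p$ correspond to subalgebras of codimension one in $A/pA$. Over $\overline{\mathbb F}_p$, such a subalgebra is given by the equality of two coordinates. So their number is the number $r_p$ of two-element subsets of $\Omega$ fixed by Frobenius, which is the coefficient of $p^{-s}$ in $\zeta_{K_2}(s)$.

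The shallow subrings of index $p^{N+j}$ correspond to the subspaces of codimension $j$ in $\mathbb F_p^N$. There are $p^{j(N-j)}(1+O(1/p))$ of them. For $n\ge6$, the exponent $j(N-j)-\alpha(N+j)$ equals $-1$ when $j=k$, and it is less than $-1$ otherwise.

Let $M_p(s)$ be the sum of the term $r_pp^{-s}$, included if $n\le6$, and the term $p^{k(N-k)-(N+k)s}$, included if $n\ge6$. For $n=6$ we have $k=2$, so the latter term is $p^{6-7s}$. For small $\eta$ we have $\|M_p\|^2\ll p^{-1-\eta}$ and
\[
 \zeta_{A,p}=1+M_p+O(p^{-1-\eta}),\qquad Z_p^{-1}=1-M_p+O(p^{-1-\eta}),
\]
where $Z_p$ is the local factor of $Z$. The product of these two series is $1+O(p^{-1-\eta})$.
\end{proof}

\subsection{Asymptotics}\label{s:asymptotics}

We use the following standard Tauberian theorem; see \cite[Appendix A]{CLT}. Suppose that a Dirichlet series with nonnegative coefficients converges for $\Re s>\alpha>0$. Suppose that it continues meromorphically to $\Re s>\alpha-\eta$, with polynomial growth in $\Im s$, and that its only pole there is at $\alpha$, with leading term $C(s-\alpha)^{-b}$. Then its summatory function is $X^\alpha P(\log X)+O(X^{\alpha-\eta'})$. Here $P$ is a polynomial of degree $b-1$ with leading coefficient $C/(\alpha\,(b-1)!)$, and $\eta'>0$ can be chosen in terms of $\alpha$, $\eta$, $b$ and the growth exponent.

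\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:euler}, we have $\zeta_A=HZ$, with $H$ holomorphic and bounded on $\Re s>\alpha-\eta$ and $H(\alpha)>0$. The function $Z$ has polynomial growth there, with exponent bounded in terms of $n$. Its only pole is at $s=\alpha$, and has order $r_A$, $r_A+1$ or $1$ in the three cases. The Tauberian theorem gives the asymptotic formula.

For $n\ge7$, the residue of $Z$ is $1/(N+k)$, and $H(\alpha)=\prod_p(1-p^{-1})\zeta_{A,p}(\alpha)$. Since $\alpha(N+k)=k(N-k)+1$, the constant is as stated.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:corank}]
If $R\otimes\Z_p$ is shallow for some $p$, then $A/R$ surjects onto $A/(\Z+pA)\cong\mathbb F_p^{n-1}$. So the subrings in question are not shallow at any prime. By \eqref{e:tail} at the primes not dividing $\disc A$, and by Theorem \ref{t:local} at the others, the sum of $[A:R]^{-(\alpha-\eta)}$ over these subrings converges. Hence $O_A(X^{\alpha-\eta})$ of them have index at most $X$.
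\end{proof}

\appendix

\section{Properties of the exponents}\label{s:appendix}

Throughout, put $q(k)=\sigma(M+k)-k(M-k)$, so that $\kappa_M(\sigma)=\min_kq(k)$ and
\begin{equation}\label{e:difference}
 q(k+1)-q(k)=\sigma-(M-2k-1).
\end{equation}

\subsection{Proof of Lemma \ref{l:exponents}}

We have
\[
 \frac{k(M-k)}{M+k}=k-\frac{2k^2}{M+k},\qquad\frac{k(M-k)+1}{M+k}=k-\frac{2k^2-1}{M+k}.
\]
The first expression is nondecreasing in $M$. The second is strictly increasing in $M$ when $k\ge1$, and for $M\ge2$ its value at $k=1$ exceeds its value at $k=0$. This proves the monotonicity statements. The values $\gamma_1=\gamma_5=1$ are attained at $k=0$ and $k=2$, respectively.

The integers attaining $\gamma_M$ are the minimizers of $q$ for $\sigma=\gamma_M$, and the minimum is $1$. By \eqref{e:difference}, two distinct minimizers must be consecutive, say $k$ and $k+1$, and then $\sigma=a-k-1$, where $a=M-k$. The equation $q(k)=1$ becomes $a(a-1)=2k(k+1)+1$. Its two sides have different parity, so the minimizer is unique. \qed

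\subsection{Proof of Lemma \ref{l:LP}}

Let $k$ be the least minimizer of $q$, and put
\[
 a=M-k,\qquad D=a-k,\qquad t=\sigma-D+1,\qquad\kappa=q(k)=\sigma(a+2k)-ak.
\]
If $k\ge1$, then $q(k)<q(k-1)$, so $\sigma<D+1$ by \eqref{e:difference}. Thus $t<2$ and $D\ge0$. If $k=0$, then $D=M$. In both cases $k<M$, and $q(k+1)\ge q(k)$ gives $t\ge0$.

We will bound $\Psi$ by a linear form that agrees with it at the coweight with $a$ entries equal to $1$ and $k$ entries equal to $2$, and then sum by parts.

\subsubsection{A linear bound}

For $1\le l\le k$ and $r\ge1$, put
\[
 w_l=2l-t>0,\qquad\theta_{r,l}=\min\bigl(1,(w_l-r+1)_+\bigr).
\]
For every integer $r_0\ge1$ we have
\begin{equation}\label{e:theta}
 \sum_{r\ge r_0}\theta_{r,l}=(w_l-r_0+1)_+.
\end{equation}
Since $a+l-1-w_l=\sigma+k-l\ge0$, the weight $\theta_{r,l}$ vanishes for $r\ge a+l$. It also vanishes for $r>2k$.

In \eqref{e:Psi}, bound $\min(\mu_m,\nu_r)$ by $\mu_m$ when $m\le a$, and by $\theta_{r,l}\nu_r+(1-\theta_{r,l})\mu_m$ when $m=a+l$. Then subtract $\sigma\sum_r\mu_r$. Leaving aside the terms $\nu_r$, the coefficient of $\mu_m$ for $m\le a$ is
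\[
 (m-1)-(M-m)-\sigma=-(2a-2m+t).
\]
For $m=a+l$ it is $(m-1-w_l)-(M-m)-\sigma=0$. Therefore
\[
 \Psi(\mu)-\sigma\sum_r\mu_r\le\sum_{l=1}^k\sum_r\theta_{r,l}\nu_r-\sum_{r=1}^a(2a-2r+t)\mu_r.
\]
Write the right-hand side as $-\sum_{i=1}^MQ_i(\mu_i-\mu_{i-1})$, with $\mu_0=0$. Then $-Q_i$ is the sum of its coefficients of $\mu_i,\dots,\mu_M$. In particular,
\[
 Q_1=a(a-1+t)-2k(k+1-t)=\kappa.
\]
It remains to prove that $Q_i\ge0$ for all $i\ge2$, and that $Q_i>0$ when $\sigma>\beta_M$ and $2\le i\le\lceil M/2\rceil$.

\subsubsection{The range $i\ge k+2$}

The terms $\nu_r$ with $r\le2k$ involve only $\mu_1,\dots,\mu_{k+1}$. So $Q_i=\sum_{r=i}^a(2a-2r+t)$, which is nonnegative, and positive if $i<a$. If $k+2\le i\le\lceil M/2\rceil=k+\lceil D/2\rceil$, then $D\ge3$, and so $i<a$.

\subsubsection{The range $2\le i\le k+1$}

Here $k\ge1$ and $0\le t<2$. Put $j=k+1-i$, so that $0\le j\le k-1$. The two indices in $\nu_r$ are at least $i$ when $r\ge2i-1$ and when $r\ge2i-2$, respectively. By \eqref{e:theta}, the terms $\nu_r$ contribute to $-Q_i$ the amount
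\begin{align*}
 \sum_{l=1}^k\bigl((w_l-2i+2)_++(w_l-2i+3)_+\bigr)&=\sum_{u=1}^{2j+1}(u-t)_+\\
 &=(2j+1)(j+1-t)+(t-1)_+.
\end{align*}
Also $\sum_{r=i}^a(2a-2r+t)=(j+D)(j+\sigma)$. Hence $Q_i=G(j)$, where
\[
 G(j)=(j+D)(j+\sigma)-(2j+1)(j+1-t)-(t-1)_+.
\]
This is a concave quadratic function of $j$, so we examine the two endpoints.

At $j=0$ we have $G(0)=D\sigma-(D-\sigma)_+$. If $D=0$, this is zero. If $D\ge2$, it is positive, because $\sigma\ge D-1\ge1$. If $D=1$, then $M\ge3$ and $\sigma\ge\beta_M\ge\frac12$. In that case $G(0)=\min(\sigma,2\sigma-1)$ is nonnegative, and it is positive if $\sigma>\beta_M$.

For $k=1$ there is no other value of $j$. For $k\ge2$, substituting $t=\sigma-a+k+1$ gives
\[
 G(k-1)=\min\bigl(\sigma(a+2k-2)-k(a-1),\ \ \sigma(a+2k-3)-a(k-1)\bigr).
\]
Both entries increase strictly with $\sigma$. At $\sigma_0=ak/(a+2k)\le\beta_M$ their values are
\[
 \frac{k(2k-a)}{a+2k}\qquad\text{and}\qquad\frac{a(a-k)}{a+2k}.
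\]
The second value is nonnegative, and so is the first if $a\le2k$. If $a>2k$, then $\sigma\ge D-1\ge k$, and the first entry is at least $k(2k-1)>0$. Thus $G(k-1)\ge0$, with strict inequality if $\sigma>\beta_M$.

By concavity, $Q_i\ge0$ throughout this range. If $\sigma>\beta_M$, then $Q_i>0$, except possibly when $D=0$ and $j=0$. In that case $i=k+1>\lceil M/2\rceil$. This proves Lemma \ref{l:LP}. \qed

\end{document}
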